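\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Ftwo}{{\mathbb F}_2}
\newcommand{\Zt}{{\mathbb Z}/2{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hatphi}{{\hat\phi}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The Optimal Lower Bound on 2-Selmer Ranks]{The Optimal Lower Bound on 2-Selmer Ranks of Quadratic Twists}
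\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each number field $K$, we find the largest integer $m(K)$ such that some elliptic curve over $K$ has 2-Selmer rank at least $m(K)$ in every quadratic twist. It depends only on the signature $(r_1,r_2)$ of $K$, and it exceeds Klagsbrun's bound $r_2$ exactly when $r_1\ge2$ and $[K:\Q]\ge3$. For $r_1\ge4$ it equals $r_1+r_2-2$, or $r_1-3$ if $K$ is totally real. We also show that, subject only to parity, every $r\ge m(K)$ occurs infinitely often as a 2-Selmer rank in every quadratic twist family over $K$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Small Selmer Ranks in Twist Families}

Fix a number field $K$ with $r_1$ real places and $r_2$ complex places. The \textbf{2-Selmer rank} of an elliptic curve $E/K$ is
$$d_2(E/K)=\dim_{\Ftwo}\Sel_2(E/K)-\dim_{\Ftwo}E(K)[2].$$
Write $E^d$ for the quadratic twist of $E$ by $d\in K^\times$, and let $R(E)$ be the set of integers that equal $d_2(E^d/K)$ for infinitely many square classes $d$.

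Two things are known to keep a non-negative integer out of $R(E)$. The first is constant 2-Selmer parity, which was found by Dokchitser and Dokchitser and occurs only over totally imaginary fields \cite{DD}. We say that $r$ has \textbf{permitted parity} if $r\equiv d_2(E^d/K)\pmod 2$ for some $d$. The second is due to Klagsbrun \cite{K1}, who gave infinitely many curves over each $K$ with $d_2(E^d/K)\ge r_2$ for all $d$. This disproved Conjecture 1.3 of Mazur and Rubin \cite{MR}.

Several results limit the second obstruction. It is absent when $E(K)[2]=0$, by work of Mazur--Rubin and Yu (see \cite[Theorem 1]{Yu}). When $E(K)[2]\simeq\Zt$ and $E$ has no cyclic 4-isogeny over $K$, Klagsbrun showed that $R(E)$ contains all $r\ge r_2$ of permitted parity \cite[Theorem 1.3]{K2}. When $E[2]\subset E(K)$, Yu bounded the least rank of a twist by a quantity that grows with the number of bad primes \cite[Section 5]{Yu}. Over $\Q$, the distribution of the ranks has been studied by Kane \cite{Kane}, Smith \cite{Sm}, and Pan and Tian \cite{PT}, among others. As far as we know, no lower bound better than $r_2$ has been found, nor any upper bound for the least rank that holds for all curves over a general $K$.

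We determine the best possible bound for every $K$. Put $\rho_K=r_1$ if $r_2>0$ and $\rho_K=r_1-1$ if $r_2=0$, and define
$$m(K)=\begin{cases} r_2&\text{if }\rho_K\le1,\\ r_2+1&\text{if }\rho_K=2,\\ r_2+\rho_K-2&\text{if }\rho_K\ge3.\end{cases}$$

\begin{thm}\label{lower}
Let $K$ be a number field and let $0\le m\le m(K)$. There are infinitely many elliptic curves $E/K$, with distinct $j$-invariants, such that $d_2(E^d/K)\ge m$ for every $d\in K^\times$ and $R(E)=\{m,m+1,m+2,\dots\}$. In particular, these curves do not have constant 2-Selmer parity.
\end{thm}

\begin{thm}\label{upper}
Every elliptic curve $E/K$ has infinitely many quadratic twists of 2-Selmer rank at most $m(K)$. Moreover, $R(E)$ contains every $r\ge m(K)$ of permitted parity.
\end{thm}

Thus $\max_E\min_d d_2(E^d/K)=m(K)$. Theorem \ref{lower} improves the bound of \cite{K1} for every field with $r_1\ge2$ and $[K:\Q]\ge3$, including the totally real ones, for which that bound is zero. Theorem \ref{upper} shows that no improvement is possible for the other fields.

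\begin{cor}\label{corQ}
Every elliptic curve over $K$ has a twist of 2-Selmer rank $0$ if and only if $K$ is $\Q$ or a real quadratic field. Over these fields, $R(E)=\Z_{\ge0}$ for every $E$. If $K=\Q$ and $E[2]\subset E(\Q)$, then every $r\ge0$ is the 2-Selmer rank of a positive proportion of the twists of $E$.
\end{cor}

The last assertion was conjectured by Pan and Tian \cite[Conjecture 1.5]{PT}, and we deduce it with the help of their density theorem. One cannot ask for a positive proportion in Theorem \ref{upper}, since there are families over $\Q$ in which each rank has density zero \cite[Section 1.1]{Sm}.

The curves that go beyond $r_2$ have the form
\begin{equation}\label{Et}
E_t:\ y^2=x\big((x-1)^2+tx\big),\qquad t\in128\,\OO_K,
\end{equation}
with $0<t<4$ at several real places. They have one rational point of order 2 and a rational cyclic 4-isogeny, which is the case excluded in \cite{K1} and \cite{K2}. As in \cite{K1}, we bound a Tamagawa ratio from below, using multiplicative reduction above 2. The gain is that a real place with $0<t<4$ no longer decreases the ratio. When there are exactly two such places, Hilbert reciprocity yields a further Selmer class for suitable $t$.

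Theorem \ref{upper} is deduced from a local description of $R(E)$ for every $E$ (Theorem \ref{exact}). Its proof follows the method of Mazur and Rubin \cite{MR}, in which local conditions are changed one prime at a time. We also use Selmer groups attached to local twists that need not come from a global one, an idea found in \cite{KMR} and \cite{Yu}.

\section{Selmer Groups}\label{bg}

All dimensions are over $\Ftwo$. We write $x\sim y$ if $x/y$ is a square in the field under discussion, and $\langle x\rangle$ for the group generated by the square class of $x$. The Hilbert symbol at $v$ is $(\ ,\ )_v$, and $\perp$ denotes orthogonal complements for it. A finite place is odd if it does not divide 2.

Let $E/K$ be an elliptic curve, let $\Delta$ be the discriminant of a model, and put $M=K(E[2])$. Let $S$ be a finite set of places containing those above $2\infty$, outside of which the model is integral and $\Delta$ is a unit.

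For $d\in K_v^\times$, identify $E^d[2]$ with $E[2]$ and let $L_v(d)\subset H^1(K_v,E[2])$ be the Kummer image of $E^d(K_v)$. It is its own orthogonal complement for the local Tate pairing. For an idele $\dd=(d_v)$ of $K$, define the finite group
$$\Sel_2(\dd)=\{c\in H^1(K,E[2]): c_v\in L_v(d_v)\text{ for all }v\}$$
and the sign $\eps(\dd)=\prod_v(d_v,\Delta)_v$. For a principal idele $d\in K^\times$ we have $\Sel_2(d)=\Sel_2(E^d/K)$ and $\eps(d)=1$.

\begin{lemma}\label{good2}
Let $\p\notin S$, $d\in K_\p^\times$ and $h=\dim E(K_\p)[2]$. Then $\dim L_\p(d)=h$ and $\dim H^1(K_\p,E[2])=2h$. If $\ord_\p d$ is even, $L_\p(d)$ is the unramified subgroup. If $\ord_\p d$ is odd, $L_\p(d)$ meets the unramified subgroup trivially and is the Kummer image of $E^d(K_\p)[2]$.
\end{lemma}
\begin{proof}
See Lemmas 2.2, 2.10 and 2.11 of \cite{MR}. For the final claim, an element of inertia acts as $-1$ on $E^d[4]$. So $E^d(K_\p)$ has no point of order 4, and its 2-torsion generates $E^d(K_\p)/2E^d(K_\p)$.
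\end{proof}

\begin{lemma}\label{parity}
The parity of $d_2(E^d/K)$ depends only on the square classes of $d$ at the places in $S$. If $K$ has a real place, then both parities are permitted.
\end{lemma}
\begin{proof}
Kramer's congruence \cite[Theorem 2.7 and Lemma 2.9]{MR} states that $d_2(E^d/K)-d_2(E/K)\equiv\sum_v\delta_v\pmod2$, where $\delta_v=\dim L_v(1)/(L_v(1)\cap L_v(d))$. By Hilbert reciprocity,
$$(-1)^{d_2(E^d/K)-d_2(E/K)}=\prod_v(-1)^{\delta_v}(d,\Delta)_v.$$
For $\p\notin S$, the dimension of $E(K_\p)[2]$ is odd exactly when $\Delta$ is a non-square at $\p$, so the factor at $\p$ is 1 by Lemma \ref{good2}. At a real place with $d<0$, we have $\delta_v=1$ if $\Delta>0$ and $\delta_v=0$ if $\Delta<0$. So the factor at a real place is the sign of $d$, and weak approximation gives the second claim.
\end{proof}

\begin{theorem}[Yu]\label{plus2}
If some twist of $E$ has 2-Selmer rank $r$, then $r+2\in R(E)$.
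\end{theorem}
\begin{proof}
Apply \cite[Theorem 3.2]{Yu} to that twist.
\end{proof}

Now let $\phi:E\to E'$ be an isogeny of degree 2 over $K$, with kernel $C$. We may write the twists of $E$ as
\begin{equation}\label{model}
E^d:\ dy^2=xf(x),\qquad f(x)=x^2+ax+b,\qquad D=a^2-4b,
\end{equation}
with $C=\langle(0,0)\rangle$. Then $D\sim\Delta$, $M=K(\sqrt D)$ and $K(E'[2])=K(\sqrt b)$. With $s=D/b$, we have $j(E)=256(s+1)^3/s$. We enlarge $S$ so that, for each $\phi$, $a$ is integral and $b$ and $D$ are units outside $S$.

The sequence $0\to C\to E[2]\to\phi(E[2])\to0$ gives, for $k=K$ or $K_v$, an exact sequence
\begin{equation}\label{les}
0\to\langle D\rangle\to k^\times/(k^\times)^2\xrightarrow{\ \iota\ }H^1(k,E[2])\xrightarrow{\ \phi\ }k^\times/(k^\times)^2.
\end{equation}
Put $H_v(d)=\phi(L_v(d))$. This is the local condition for the dual isogeny $\hatphi$. The local condition for $\phi$ is $\iota^{-1}(L_v(d))$, and it equals $H_v(d)^\perp$ by local duality (see \cite{Cas} or \cite[Section 3]{K2}). The formulas for descent by 2-isogeny \cite[Proposition X.4.9]{AEC} show that $H_v(d)$ consists of the classes
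\begin{equation}\label{explicit}
1,\qquad b,\qquad d\eta\ \text{ for roots }\eta\in K_v\text{ of }f,\qquad f(x)\sim dx\ \text{ for }x\in K_v\text{ with }xf(x)\sim d.
\end{equation}
The same formulas for $E':y^2=x(x^2-2ax+D)$ give
\begin{equation}\label{dualelts}
D\in H_v(d)^\perp,\qquad\text{and}\qquad d(a\pm2)\in H_v(d)^\perp\ \text{ if }b=1.
\end{equation}

Let $\Sel_\phi(\dd)$ and $\Sel_\hatphi(\dd)$ be the subgroups of $K^\times/(K^\times)^2$ cut out by the conditions $H_v(d_v)^\perp$ and $H_v(d_v)$ respectively. Note that $b\in\Sel_\hatphi(\dd)$ and $\phi(\Sel_2(\dd))\subset\Sel_\hatphi(\dd)$. The 2-adic valuation of the Tamagawa ratio is
$$u(\dd)=\dim\Sel_\phi(\dd)-\dim\Sel_\hatphi(\dd).$$
We write $u_\phi$ and $H_v^\phi$ when the isogeny has to be specified.

\begin{proposition}\label{formulas}
For every idele $\dd$,
\begin{gather}
u(\dd)=\sum_v\big(\dim H_v(d_v)^\perp-1\big)=r_2+\sum_{v\text{ not complex}}\big(1-\dim H_v(d_v)\big),\label{uform}\\
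\dim\Sel_2(\dd)=u(\dd)+\dim\Sel_\hatphi(\dd)+\dim\phi(\Sel_2(\dd))-\dim\langle D\rangle.\label{sform}
\end{gather}
For $d\in K^\times$, we have $d_2(E^d/K)\equiv u(d)\pmod2$ and
\begin{equation}\label{dform}
d_2(E^d/K)=u(d)-2+\dim\Sel_\hatphi(d)+\dim\phi(\Sel_2(d)).
\end{equation}
\end{proposition}
\begin{proof}
The first equality in \eqref{uform} is Cassels' product formula \cite{Cas}, in the form for arbitrary dual local conditions due to Greenberg and Wiles \cite[Theorem 8.7.9]{NSW}. The second holds because $g_v=\dim K_v^\times/(K_v^\times)^2$ equals $0$, $1$, $2$ or $2+[K_v:\Q_2]$ according as $v$ is complex, real, odd or above 2, and $[K:\Q]-r_1-r_2=r_2$.

By \eqref{les}, the kernel of $\phi$ on $\Sel_2(\dd)$ is $\Sel_\phi(\dd)/\langle D\rangle$. This gives \eqref{sform}, and \eqref{dform} follows since $\dim E(K)[2]=2-\dim\langle D\rangle$. Finally, $\phi(\Sel_2(d))$ is the kernel of the alternating Cassels pairing on $\Sel_\hatphi(d)$ \cite{Cas}, so the last two terms of \eqref{dform} have the same parity (see also \cite[Corollary 5.8]{DD}).
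\end{proof}

\section{Local Conditions}\label{local}

This section bounds the terms of \eqref{uform} as the twist varies. Here $v$ is fixed and $f=x^2+ax+b$ may be any polynomial over $K_v$ with $bD\ne0$. Replacing $f(x)$ by $c^{-2}f(cx)$ replaces $H_v(d)$ by $H_v(cd)$ and does not change $s=D/b$. We call this rescaling. If $b$ is a square, we can rescale so that $b=1$.

\begin{lemma}\label{goodphi}
Suppose that $v$ is odd, $a$ is integral, and $b$ and $D$ are units. If $\ord_vd$ is even, then $H_v(d)$ is the group of unit classes. If $\ord_vd$ is odd, then $H_v(d)=\langle b,d\eta\rangle$ when $f$ has a root $\eta\in K_v$, and $H_v(d)=\langle b\rangle$ otherwise.
\end{lemma}
\begin{proof}
The first case is that of good reduction. In the second, $H_v(d)$ is the image of $E^d(K_v)[2]$ as in Lemma \ref{good2}, and \eqref{explicit} applies.
\end{proof}

\begin{lemma}\label{nontrivial}
\begin{enumerate}[(i)]
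\item If $f$ has a root $\eta\in K_v$, then $H_v(d)$ is non-trivial for all $d\not\sim\eta$.
\item If $v$ is finite, then $H_v(d)$ is non-trivial for some $d$.
\item Let $v$ be real. If $D<0$, then $H_v(d)$ is trivial for all $d$. If $D>0$ and $b>0$, then $H_v(d)$ is trivial exactly when $d$ has the sign of the roots of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is clear from \eqref{explicit}. For (ii) we may then assume that $f$ is irreducible. Together with 1, the values of $f$ represent all classes of norms from $K_v(\sqrt D)$. These form a subgroup of index 2 in a group of order at least 4, so some $f(x)$ is a non-square. Take $d=xf(x)$ if $x\neq 0$, and any $d$ if $x=0$. In (iii), $f$ is positive if $D<0$. If both roots have the sign of $d$, then every real point of $E^d$ has $dx\ge0$. The remaining case follows from (i).
\end{proof}

The next lemma is a version, in terms of $s$, of the local calculations in Section 3 of \cite{K1}.

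\begin{lemma}\label{small}
Let $v$ be finite.
\begin{enumerate}[(i)]
\item If $\ord_vs>\ord_v256$, then $H_v(d)\subset\langle-2ad\rangle$ for all $d$.
\item If $v$ is odd, $\ord_vs\ge0$ and $b\in\langle D\rangle$, then $\dim H_v(d)\le1$ for all $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $a^2/b=s+4\ne0$. Rescaling by $c=-a/2$ gives $f=(x-1)^2-\delta$, where $\delta=s/(s+4)$ satisfies $\ord_v\delta>\ord_v64$. We must now show that $H_v(d)\subset\langle d\rangle$. Recall that $1+z$ is a square when $\ord_vz>\ord_v4$. If $\ord_v(x-1)>\ord_v4$, then $x$ is a square and $dx\sim d$. For all other $x$, including $x=0$, the value $f(x)=(x-1)^2(1-\delta/(x-1)^2)$ is a non-zero square. The claim follows from \eqref{explicit}.

(ii) If $D$ is not a square, then $H_v(d)$ lies in $\langle D\rangle^\perp$, which has order 2. Otherwise $b$ is a square and we rescale so that $b=1$ and $s=a^2-4$. Now use (i) if $\ord_vs>0$, and Lemma \ref{goodphi} if $\ord_vs=0$.
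\end{proof}

The following partial converse accounts for the loss of one in the definition of $\rho_K$ for totally real fields.

\begin{lemma}\label{large}
If $v$ is finite, $b$ is a square and $\ord_vs<\ord_v16$, then $\dim H_v(d)\ge2$ for some $d$.
\end{lemma}
\begin{proof}
Rescale so that $f=(x+1)^2+\tau x$. Since $s=\tau(\tau+4)$, we have $\ord_v\tau<\ord_v4$.

Suppose $v$ is odd. If $\ord_v(\tau x)=-1$, then $x$ is integral, so $f(x)\sim\tau x$ and $xf(x)\sim\tau$. Hence $H_v(\tau)$ contains both classes of odd valuation.

Suppose $v\mid2$. Let $e=\ord_v2$, let $\m$ be the maximal ideal, and choose a unit $w$ such that the square root of $\xi=1+4w$ generates the unramified quadratic extension. Every $x\in4w\tau^{-1}(1+\m)$ lies in $\m$ and satisfies $f(x)/(x+1)^2\in\xi+4\m$, so $f(x)\sim\xi$. Every unit is a square times an element of $1+\m$. Therefore $\xi\in H_v(d)$ for all $d$ with $\ord_vd\equiv\ord_v\tau\pmod2$.

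It now suffices to find a unit $x$ with $\ord_vf(x)=\ord_v\tau$ and $f(x)\notin\langle\xi\rangle$. If $-\tau\notin\langle\xi\rangle$, take $x=-1$. Otherwise $\ord_v\tau$ is even, hence at most $2e-2$. Take $x=-1+z$ with $\ord_vz=2e-1$. Then
$$f(x)=-\tau\,(1-z-z^2/\tau),\qquad\ord_v(z^2/\tau)\ge2e.$$
The last factor differs from 1 by an element of odd valuation less than $2e$, so its square root generates a ramified extension. Thus $f(x)\notin\langle\xi\rangle$.
\end{proof}

\section{Twists of Prescribed Rank}\label{twists}

Following Smith \cite{Sm}, call a 2-isogeny $\phi$ \textbf{balanced} if $K(E[2])=K(E'[2])$, that is, if $b\sim D$. We say that $E$ has \textbf{type B} if it has a balanced isogeny, \textbf{type C} if $E(K)[2]\simeq\Zt$ and $b\sim1$, and \textbf{type A} otherwise. So $E$ has type A exactly when none of its 2-isogenies has $b\in\langle D\rangle$.

If $\phi$ is balanced, Lemma \ref{goodphi} gives $\dim H_\p(d)=1$ for all $\p\notin S$ and all $d$. Hence $u_\phi(\dd)$ depends only on the components of $\dd$ in $S$. By weak approximation and Proposition \ref{formulas}, its parity is the same for all balanced $\phi$.

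If $E$ has type C, we replace it by a twist so that $b=1$, and we put $\beta_\pm=-a\pm2$. Then $\beta_+\beta_-=D$. If $f$ has a root $\eta\in K_v$, then
\begin{equation}\label{beta}
\beta_\pm=(\eta\pm1)^2/\eta\sim\eta.
\end{equation}
Call an idele $\dd$ \textbf{blocked} if one of the three ideles $D$, $\beta_+\dd$, $\beta_-\dd$ has its $v$-component in $H_v(d_v)$ for every $v$.

Our aim in this section is the following description of $R(E)$.

\begin{theorem}\label{exact}
Let $r\ge0$ be an integer.
\begin{enumerate}
\item[(A)] If $E$ has type A, then $r\in R(E)$ if and only if $r$ has permitted parity.
\item[(B)] If $E$ has type B, then $r\in R(E)$ if and only if there is an idele $\dd$ such that $r-u_\phi(\dd)$ is even and non-negative for every balanced $\phi$.
\item[(C)] If $E$ has type C, then $r\in R(E)$ if and only if there is an unblocked idele $\dd$ with $\eps(\dd)=1$ and $u(\dd)=r+2$.
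\end{enumerate}
\end{theorem}

Part (A) is known when $E[2]\not\subset E(K)$ \cite{MR,K2,Yu}, and over $\Q$ parts (A) and (B) also follow from \cite{Kane,PT,Sm}. Our proof treats these cases along with the new ones.

A prime $\p$ is \textbf{free} for $\dd$ if $\p\notin S$ and $\ord_\p d_\p$ is even. For such $\p$, let $\dd[\p]$ be the idele obtained by multiplying $d_\p$ by a uniformizer. Then $\eps(\dd[\p])=\eps(\dd)$ exactly when $\Delta$ is a square at $\p$. For $E$ of type C, Lemma \ref{goodphi} and \eqref{beta} give the following.
\begin{enumerate}
\item[(C1)] If $\p$ splits in $M$, then $\dd'=\dd[\p]$ has $H_\p(d'_\p)=\langle\beta_+d'_\p\rangle$, $u(\dd')=u(\dd)$ and $\eps(\dd')=\eps(\dd)$.
\item[(C2)] If $\p$ is inert in $M$, then $\dd'=\dd[\p]$ has $H_\p(d'_\p)$ trivial. So $\dd'$ is unblocked, $u(\dd')=u(\dd)+1$ and $\eps(\dd')=-\eps(\dd)$.
\end{enumerate}

The next two lemmas adapt \cite[Section 3]{MR} and \cite[Section 4]{Yu}.

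\begin{lemma}\label{oneprime}
Let $\p$ be free for $\dd$. Localization at $\p$ has the same kernel on $\Sel_2(\dd)$ and on $\Sel_2(\dd[\p])$. The dimensions $i$ and $i'$ of its two images satisfy $i+i'\le\dim E(K_\p)[2]$.
\end{lemma}
\begin{proof}
The first claim is clear. Consider the global classes that satisfy the conditions $L_v(d_v)$ at all $v\ne\p$. By reciprocity their image in $H^1(K_\p,E[2])$ is isotropic, so it has dimension at most $\dim E(K_\p)[2]$. It contains both images, and these meet trivially by Lemma \ref{good2}.
\end{proof}

\begin{lemma}\label{global}
Let $\dd$ be an idele and let $T\supset S$ be a finite set outside of which all primes are free for $\dd$.
\begin{enumerate}[(i)]
\item For infinitely many primes $\q\notin T$, there is a $d\in K^\times$ with $d\sim d_v$ for $v\in T$, whose valuation is odd at $\q$ and even at all other primes outside $T$. For any such $\q$, $\Delta$ is a square at $\q$ if and only if $\eps(\dd)=1$.
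\item If $\eps(\dd)=(-1)^{\dim E(K)[2]}$, then for infinitely many of these $\q$ we have $d_2(E^d/K)=\dim\Sel_2(\dd)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be the maximal abelian extension of $K$ of exponent 2 unramified outside $T$. It is the class field of the group of ideles generated by $K^\times$, the squares, and $\prod_{v\notin T}\OO_v^\times$. Thus $d$ exists whenever the Frobenius of $\q$ in $N/K$ is the Artin symbol of $\dd$. Hilbert reciprocity gives $(d,\Delta)_\q=\eps(\dd)$, which proves (i).

In (ii) we can arrange that $E(K_\q)[2]=E(K)[2]$. If $E(K)[2]\ne0$, this is automatic by (i). If $E(K)[2]=0$, then the Artin symbol of $\dd$ is trivial on $N\cap M=K(\sqrt\Delta)$, so by Chebotarev's theorem we may also require the Frobenius of $\q$ to have order 3 in $\Gal(M/K)$.

By Lemma \ref{good2}, $\Sel_2(d)=\Sel_2(\dd[\q])$ for a suitable choice of uniformizer, and the classes of $E^d(K)[2]$ in this group localize onto $L_\q(d)$. In Lemma \ref{oneprime} we therefore have $i'=\dim E(K)[2]$ and $i=0$. Hence $\dim\Sel_2(d)=\dim\Sel_2(\dd)+\dim E(K)[2]$.
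\end{proof}

A \textbf{split modification} of $\dd$ is an idele obtained from it by finitely many steps $\dd\mapsto\dd[\p]$ at free primes that split completely in $M$. It has the same sign $\eps$ and the same components in $S$.

\begin{proposition}\label{descent}
Every idele has a split modification $\dd$ such that either $\dim\Sel_2(\dd)\le1$, or $E$ has a 2-isogeny $\phi$ over $K$ with $\Sel_\hatphi(\dd)\subset\langle D\rangle$.
\end{proposition}
\begin{proof}
Choose a split modification $\dd$ for which $X=\Sel_2(\dd)$ has least dimension. If $E(K)[2]\simeq\Zt$, so that $E$ has a unique 2-isogeny $\phi$, choose among these one for which $\dim\phi(X)$ is largest. Assume that $\dim X\ge2$.

Restriction $H^1(K,E[2])\to\Hom(G_M,E[2])$ is injective, because $E[2]$ is free over the group ring of a Sylow 2-subgroup of $\Gal(M/K)$. So the evaluation maps $\mathrm{ev}_\sigma:X\to E[2]$, for $\sigma\in G_M$, form a vector space of linear maps with no common kernel. By Chebotarev's theorem, each is the localization map at some free prime that splits completely in $M$. None has rank 2, since Lemma \ref{oneprime} would then give a smaller Selmer group. Now two maps of rank 1 with different kernels and different images have a sum of rank 2. As $\dim X\ge2$, the non-zero $\mathrm{ev}_\sigma$ do not all have the same kernel, and it follows that they all have the same image $C$. The line $C$ is $G_K$-stable, since $c(g\sigma g^{-1})=g\,c(\sigma)$ for $c\in X$, $g\in G_K$ and $\sigma\in G_M$. Let $\phi$ be the isogeny with kernel $C$. Then $\phi(X)$ becomes trivial over $M$, so $\phi(X)\subset\langle D\rangle$.

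Suppose that some $z\in\Sel_\hatphi(\dd)$ is not in $\langle D\rangle$, and so is a non-square in $M$. A group is not a union of two proper subgroups, so some $\sigma\in G_M$ has $\mathrm{ev}_\sigma\ne0$ and moves $\sqrt z$. Hence there is a free prime $\p$, split completely in $M$, at which $z$ is a non-square and $X$ has 1-dimensional image. Put $X'=\Sel_2(\dd[\p])$. By minimality and Lemma \ref{oneprime}, the image of $X'$ at $\p$ is also 1-dimensional and $\dim X'=\dim X$. So the preceding paragraph applies to $X'$. It gives the same line $C$, because $X\cap X'$ has dimension $\dim X-1>0$. Thus $\phi(X')\subset\langle D\rangle$. We conclude that $\phi(X')\subset\phi(X)$: this is trivial if $D\sim1$, and otherwise it follows from the choice of $\dd$.

Take $c'\in X'$ ramified at $\p$, and $c\in X$ with $\phi(c)=\phi(c')$. By \eqref{les}, $c'-c=\iota(y)$ for some $y\in K^\times$. Then $\ord_\p y$ is odd, and $y\in H_v(d_v)^\perp$ for all $v\ne\p$. As $z$ is the non-trivial unit class at $\p$, we get $\prod_v(y,z)_v=(y,z)_\p=-1$. This contradicts Hilbert reciprocity.
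\end{proof}

For curves of type C, the last prime $\q$ has to split in $M$ if $u$ is not to increase. This calls for a different argument.

\begin{proposition}\label{descentC}
Let $E$ have type C, and let $\dd$ be an unblocked idele with $\eps(\dd)=1$ and $u(\dd)\ge2$. Then $u(\dd)-2\in R(E)$.
\end{proposition}
\begin{proof}
Consider the groups
\begin{align*}
Y(\dd)&=\{(z,j)\in K^\times/(K^\times)^2\times\Zt:\ z(\beta_+d_v)^j\in H_v(d_v)\text{ for all }v\},\\
Y^*(\dd)&=\Big\{y\in\Sel_\phi(\dd):\ \prod_v(y,\beta_+d_v)_v=1\Big\}.
\end{align*}
To say that $\dd$ is unblocked is to say that $z\notin\langle D\rangle$ for every non-identity element $(z,j)$ of $Y(\dd)$. The elements with $j=0$ form $\Sel_\hatphi(\dd)$. If there is an element with $j=1$, then $Y^*(\dd)=\Sel_\phi(\dd)$ by reciprocity, and in any case $Y^*(\dd)$ has index at most 2 in $\Sel_\phi(\dd)$. Therefore
$$\dim Y^*(\dd)\ge\dim Y(\dd)+u(\dd)-1.$$

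Suppose that $Y(\dd)$ has a non-identity element $(z,j)$. Then $\dim Y^*(\dd)\ge2$, so there is a $y\in Y^*(\dd)$ outside $\langle D\rangle$. Both $y$ and $z$ are non-squares in $M$. As before, there is a free prime $\p$, split in $M$, at which both are non-squares. Let $\dd'=\dd[\p]$ and let $(z',j')\in Y(\dd')$. Reciprocity and the definition of $Y^*(\dd)$ give
$$\prod_v\big(y,z'(\beta_+d_v)^{j'}\big)_v=1.$$
Each factor with $v\ne\p$ is 1, and hence so is the factor at $\p$. Since $\beta_+d_\p$ has even valuation, so does $z'$, and therefore $(z',j')\in Y(\dd)$. By (C1) we also have $z'\in\langle\beta_+d'_\p\rangle$ at $\p$, so $z'$ is a square at $\p$. Thus $Y(\dd')$ is a subgroup of $Y(\dd)$ that omits $(z,j)$. In particular $\dd'$ is unblocked, and it has the same $u$ and $\eps$ as $\dd$. Repeating this step, we may assume that $Y(\dd)$ is trivial.

Take $T$, $\q$ and $d$ as in Lemma \ref{global}(i). The prime $\q$ splits in $M$, so $u(d)=u(\dd)$. Given $w\in\Sel_\hatphi(d)$, put $j=\ord_\q w\bmod2$ and $z=w(\beta_+d)^j$. Then $z$ has even valuation at all primes outside $T$, and $z(\beta_+d_v)^j\sim w$ for $v\in T$. So $(z,j)\in Y(\dd)$, which forces $w\sim1$. Hence $\Sel_\hatphi(d)$ is trivial, and \eqref{dform} gives $d_2(E^d/K)=u(\dd)-2$. There are infinitely many choices of $\q$.
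\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We first show that the conditions are necessary. This is clear in (A).

In (B), let $\phi$ be balanced. The image of $E^d(K)[2]$ in $\phi(\Sel_2(d))$ contains $b\not\sim1$ if $E(K)[2]\simeq\Zt$, and it contains $d\eta$ if $f$ has a root $\eta\in K$. By \eqref{dform},
\begin{equation}\label{Bbound}
d_2(E^d/K)\ge u_\phi(d)
\end{equation}
for all $d$ in the first case, and for all $d\not\sim\eta$ in the second. The two sides have the same parity, so we may take $\dd=d$ for all but at most three of the twists of rank $r$.

In (C), choose $d\not\sim\beta_\pm$ with $d_2(E^d/K)=r$. By Proposition \ref{formulas}, $k=r+2-u(d)$ is even and non-negative. If $k=0$, then $\Sel_\hatphi(d)$ is trivial. It therefore contains none of $D$ and $\beta_\pm d$, so $d$ is unblocked. If $k>0$, apply (C2) to $d$ a total of $k$ times.

Sufficiency in (C) is Proposition \ref{descentC}. For sufficiency in (A), start from a principal idele $d_0$ with $d_2(E^{d_0}/K)\equiv r\pmod 2$, and in (B) start from the given idele. Its sign is $1$ if $\dim E(K)[2]$ is even. If $E(K)[2]\simeq\Zt$, we can make the sign $-1$ by changing the idele at a free prime inert in $M$. Now pass to the split modification $\dd$ of Proposition \ref{descent} and apply Lemma \ref{global}(ii). This shows that $r'=\dim\Sel_2(\dd)$ lies in $R(E)$. The components in $S$ have not changed, so $r'\equiv r\pmod2$, by Lemma \ref{parity} in (A) and by Proposition \ref{formulas} in (B).

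If $r'\le1$, then $r'\le r$ by parity. Otherwise $b\in\Sel_\hatphi(\dd)\subset\langle D\rangle$ for some $\phi$. We are then in case (B) and $\phi$ is balanced. By \eqref{sform}, $r'\le u_\phi(\dd)+1\le r+1$, and again $r'\le r$ by parity. Theorem \ref{plus2} now gives $r\in R(E)$.
\end{proof}

\section{Proofs of the Main Theorems}\label{proofs}

We first make Theorem \ref{exact} explicit for curves of type C.

\begin{proposition}\label{boundC}
Let $E$ have type C, let $\rho$ be the number of real places at which $D<0$, and let $u_0$ be the least value of $u$ on ideles. Then $u_0\le r_2+\min(\rho,\rho_K)$. An integer $r\ge0$ lies in $R(E)$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\rho\ge1$ and $r\ge u_0-1$;
\item $\rho\ge3$ and $r\ge u_0-2$;
\item $\rho=0$, $r\ge r_2$, and $r$ has permitted parity.
\end{enumerate}
If $\rho=0$ and $r_2\ge1$, then $R(E)$ contains $r_2-1$ or $r_2$.
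\end{proposition}
\begin{proof}
Choose $\dd_0$ so that each component maximizes $\dim H_v$, with components 1 outside $S$. Then $u(\dd_0)=u_0$. By Lemma \ref{nontrivial}, the term $1-\dim H_v$ in \eqref{uform} is 1 at the $\rho$ real places with $D<0$ and is at most 0 elsewhere. So $u_0\le r_2+\rho$. If $\rho>\rho_K$, then $K$ is totally real and $D=a^2-4$ lies in $[-4,0)$ at every real place. Then $D/16$ has norm of absolute value less than 1, so it is not an algebraic integer. By Lemma \ref{large} some term is negative, and $u_0\le\rho-1=\rho_K$.

Put $\omega(\dd)=(-1)^{u(\dd)}\eps(\dd)$. We claim that, for $r\ge0$,
\begin{equation}\label{suff}
u(\dd)\le r+1\ \text{ and }\ \omega(\dd)=(-1)^r\quad\Longrightarrow\quad r\in R(E).
\end{equation}
Indeed, applying (C2) a total of $r+2-u(\dd)\ge1$ times gives an unblocked idele with $u=r+2$ and $\eps=1$.

Changing the sign of the component at a real place with $D<0$ changes $\eps$ and preserves $u$. So (i) follows from \eqref{suff}. In (ii) only $r=u_0-2$ remains. Give $\dd_0$ opposite signs at two such places, and use a third to arrange that $\eps(\dd_0)=1$. At these places $H_v$ is trivial, $D<0$ and $\beta_-<0<\beta_+$. Hence $\dd_0$ is unblocked, and Theorem \ref{exact} applies.

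Let $\rho=0$. Up to a constant sign, $\omega$ is a product of factors that each depend on one component. In (iii) it takes the value $(-1)^r$ at some principal idele, by Proposition \ref{formulas}. It therefore takes this value at an idele $\dd$ that differs from $\dd_0$ in at most one component. Since $1-\dim H_v\le1$, we have $u(\dd)\le r_2+1$, and \eqref{suff} applies. For the last claim, apply \eqref{suff} to $\dd_0$ and to the $r\in\{r_2-1,r_2\}$ with $(-1)^r=\omega(\dd_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
There are three constructions. Each gives infinitely many values of $s=D/b$, and so infinitely many values of $j=256(s+1)^3/s$.

\medskip\noindent
\emph{Case 1: $m\le r_2$.} Fix $r_2-m$ odd primes. By the Chinese remainder theorem, there are infinitely many $\lambda\in K^\times$ that have poles at exactly these primes, satisfy $\ord_v\lambda>\ord_v16$ for $v\mid2$, and make $c=\lambda^2+4$ a non-residue at one further odd prime. Let $E$ be the curve $y^2=x(x^2+cx+c)$. (For $\lambda\in32\Z$ these have the $j$-invariants of the curves in \cite{K1}.) Here $D=c\lambda^2$ and $s=\lambda^2$, so $E(K)[2]\simeq\Zt$ and $\phi$ is balanced.

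At a pole of $\lambda$, $c$ is a local square, and the largest value of $\dim H_v$ is 2 by Lemma \ref{large}. At every other non-complex place the largest value is 1, by Lemmas \ref{nontrivial} and \ref{small}. So the least value of $u$ is $r_2-(r_2-m)=m$. The value $m+1$ is also taken, since $H_v(-2a)$ is trivial for $v\mid2$. Now \eqref{Bbound} gives $d_2(E^d/K)\ge m$ for all $d$, and Theorem \ref{exact} gives $R(E)=\Z_{\ge m}$.

\medskip
In the other two cases $E$ is the curve $E_t$ of \eqref{Et}, with $t\in128\,\OO_K$ and with $0<t<4$ at exactly $\rho\ge2$ real places. Thus
$$a=t-2,\qquad b=1,\qquad s=D=t(t-4)\in512\,\OO_K,\qquad\beta_+=4-t,\qquad\beta_-=-t.$$
The curve has type C, and $D$ is negative at exactly those $\rho$ places. There $H_v(d)$ is trivial. At every other place $\dim H_v(d)\le1$, by Lemma \ref{small} when $v$ is finite. By \eqref{uform},
\begin{equation}\label{ubound}
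u(d)\ge r_2+\rho\quad\text{for all }d\in K^\times,
\end{equation}
with equality only if $\dim H_v(d)=1$ at all finite places.

\medskip\noindent
\emph{Case 2: $m\ge r_2+2$.} Put $\rho=m-r_2+2$, so that $4\le\rho\le\rho_K$. Fix an archimedean place $v_0$, complex if possible. There are $\rho_K$ real places other than $v_0$. By strong approximation, $128\,\OO_K$ is dense in $\prod_{v\mid\infty,\,v\ne v_0}K_v$. So it has infinitely many elements $t$ in a bounded subset of this product, with $0<t<4$ at $\rho$ chosen real places and $t>4$ at the remaining real places other than $v_0$. All but finitely many of them have absolute value greater than 4 at $v_0$. For these $t$, \eqref{dform} and \eqref{ubound} give $d_2(E^d/K)\ge r_2+\rho-2=m$ for all $d$. Proposition \ref{boundC}(ii) gives $R(E)=\Z_{\ge m}$.

\medskip\noindent
\emph{Case 3: $m=r_2+1$.} Here $\rho_K\ge2$, so $K$ has two real places $v_1,v_2$ and a third archimedean place $v_0$. By Dirichlet's theorem for ray classes, there is a generator $\gamma\equiv1\pmod8$ of a prime ideal that is negative at $v_1,v_2$ and positive at all other real places. We have $(\gamma,-1)_v=1$ for all $v\ne v_1,v_2$. This is clear away from $(\gamma)$, and at $(\gamma)$ it follows from reciprocity.

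The quadric
$$x_0^2+x_1^2-\gamma(x_2^2+x_3^2)=1$$
is the norm-one group of the quaternion algebra $(-1,\gamma)_K$, which splits at $v_0$. By strong approximation \cite[Theorem 7.12]{PR}, its $K$-points are dense in its finite adelic points. For each $n\ge3$, we can therefore find an $\OO_K$-point as close as we like to $(\sqrt{1+4^n\gamma},0,2^n,0)$ at all $v\mid2$. Choose one with $x_2^2+x_3^2\in4^n(1+8\,\OO_K)$, and put
$$t=-4\gamma(x_2^2+x_3^2),\qquad\text{so that}\qquad4-t=4(x_0^2+x_1^2).$$
Then $t\in256\,\OO_K$, and different $n$ give different $s$. The elements $\beta_+$, $\beta_-$, $D$ and $-2a$ are squares at every $v\mid2$. Moreover $D$ is $\gamma$ times a non-zero sum of two squares. So $D$ is negative exactly at $v_1$ and $v_2$, and $(D,-1)_v=1$ for all other $v$. In particular $\rho=2$.

Let $d\in K^\times$. If $u(d)\ge r_2+3$, then $d_2(E^d/K)\ge r_2+1$ by \eqref{dform}. Otherwise equality holds in \eqref{ubound}, and it suffices to show that $\Sel_\hatphi(d)$ is non-trivial. We claim that
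\begin{equation}\label{both}
\beta_+d,\ \beta_-d\in H_v(d)\quad\text{for all }v\ne v_1,v_2.
\end{equation}
If $D$ is a square at $v$, this follows from \eqref{explicit} and \eqref{beta}. If not, then $v$ is odd, and $(D,D)_v=(D,-1)_v=1$ shows that $\langle D\rangle^\perp=\langle D\rangle$ and that this group contains $-1$. Since $H_v(d)$ is a non-trivial subgroup of $\langle D\rangle^\perp$, we get $H_v(d)=\langle D\rangle=H_v(d)^\perp$. This group contains $-\beta_\pm d$ by \eqref{dualelts}, which proves \eqref{both}.

By \eqref{both} and \eqref{dualelts}, $(\beta_+d,D)_v=1$ for all $v\ne v_1,v_2$. Reciprocity now shows that $\beta_+d$ has the same sign at $v_1$ and at $v_2$. As $\beta_+\beta_-$ is negative at both places, one of $\beta_\pm d$ is positive at both, and so lies in $\Sel_\hatphi(d)$. It is not a square. Indeed, at $v\mid2$ it has the class of $d$, and $\langle d\rangle$ contains the non-trivial group $H_v(d)$ by Lemma \ref{small}(i). Hence $d_2(E^d/K)\ge r_2+1$ for all $d$. Proposition \ref{boundC}(i) gives $R(E)=\Z_{\ge r_2+1}$.
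\end{proof}

For the upper bound it remains to treat curves of type B, which may have several balanced isogenies.

\begin{proposition}\label{boundB}
If $E$ has type B, then $R(E)$ contains every $r\ge r_2$ of permitted parity. If also $r_2\ge1$, then $R(E)$ contains $r_2-1$ or $r_2$.
\end{proposition}
\begin{proof}
At each finite $v\in S$, choose $d_v$ so that $H^\phi_v(d_v)$ is non-trivial for all balanced $\phi$. If $E(K)[2]\simeq\Zt$, this is possible by Lemma \ref{nontrivial}(ii). Otherwise Lemma \ref{nontrivial}(i) excludes at most three square classes, and there are at least four. Put $d_v=1$ at complex places and outside $S$.

Suppose that $K$ is totally imaginary. Then all the terms $1-\dim H_v^\phi$ in \eqref{uform} are at most 0, so $u_\phi(\dd)\le r_2$ for all balanced $\phi$. Recall that these numbers have a common parity. If the other parity is permitted, it is the parity of $u_\phi$ at some principal idele, so it can be reached by changing one component of $\dd$. After this change, $u_\phi\le r_2+1$ for all balanced $\phi$. Both claims now follow from Theorem \ref{exact}.

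Suppose that $K$ has a real place. For balanced $\phi$, the numbers $b$ and $a^2-4b$ have the same sign at each real place, so both are positive. By Lemma \ref{nontrivial}(iii), changing one real sign of $\dd$ changes every such $u_\phi$ by $\pm1$. By Theorem \ref{exact}, it is therefore enough to choose the real signs so that $u_\phi(\dd)\le r_2$ for all balanced $\phi$. If there is only one such $\phi$, choose them to make every $H_v^\phi$ non-trivial.

Otherwise write $E$ as $y^2=(x-e_1)(x-e_2)(x-e_3)$, and let $\phi_i$ have kernel generated by $(e_i,0)$. The roots of the corresponding $f$ are the $e_j-e_i$ with $j\ne i$. The product of the three coefficients $b$ is $-1$ times a square, so exactly two isogenies are balanced, say $\phi_1$ and $\phi_2$. The group $L_v(d_v)$ has dimension $g_v=\dim K_v^\times/(K_v^\times)^2$ and injects into $H_v^{\phi_1}(d_v)\times H_v^{\phi_2}(d_v)$. So \eqref{uform} gives
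\begin{equation}\label{sum}
u_{\phi_1}(\dd)+u_{\phi_2}(\dd)\le\sum_v(g_v-2)=0.
\end{equation}
At a real place, $H_v^{\phi_1}(d_v)$ is trivial exactly when $d_v\sim e_2-e_1$, and $H_v^{\phi_2}(d_v)$ is trivial exactly when $d_v\sim e_1-e_2$. Start with $d_v\sim e_1-e_2$ at all real places, so that $u_{\phi_1}\le r_2$. If $u_{\phi_2}\le r_2$, we are done. If not, change the signs one at a time. Each change lowers $u_{\phi_2}$ by 1, and $u_{\phi_2}\le r_2$ once all have been changed. So at some stage $u_{\phi_2}=r_2$, and then $u_{\phi_1}\le-r_2\le r_2$ by \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $r\ge m(K)$ have permitted parity. Then $r\in R(E)$ by Theorem \ref{exact} for type A, and by Proposition \ref{boundB} for type B. For type C we use Proposition \ref{boundC}. Part (iii) applies if $\rho=0$. Part (i) applies if $\rho\in\{1,2\}$, since then $u_0-1\le r_2+\min(2,\rho_K)-1\le m(K)$. Part (ii) applies if $\rho\ge3$, since then $u_0-2\le r_2+\rho_K-2\le m(K)$.

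If both parities are permitted, this shows that $m(K)\in R(E)$. Otherwise $K$ is totally imaginary by Lemma \ref{parity}, and $m(K)=r_2\ge1$. In that case $R(E)$ contains $0$ or $1$ for type A, and it contains $r_2-1$ or $r_2$ for types B and C.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corQ}]
We have $m(K)=0$ exactly when $r_2=0$ and $r_1\le2$. Both parities are permitted over these fields, so the first two assertions follow from Theorems \ref{lower} and \ref{upper}. Now let $K=\Q$ and $E[2]\subset E(\Q)$. By \cite[Proposition 1.4]{PT}, a 2-Selmer rank occurs with positive density as soon as it occurs for one twist that has a bad prime outside a certain finite set depending on the family. All but finitely many twists have such a prime, so this applies to every $r\in R(E)=\Z_{\ge0}$.
\end{proof}

\end{document}
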